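\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rd}{rd}

\begin{document}

\title[Number fields ramified at one prime]{Root discriminants of number fields ramified at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We use Lang torsors and a graded Golod--Shafarevich inequality to construct, for every prime $p \geq 11$, infinitely many Galois number fields which are unramified outside $p$ and have root discriminant less than $p^{1 + 11/(p-1)}$.
\end{abstract}
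\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\textbf{Context.} The root discriminant of a number field $L$ is $\rd(L) = |d_L|^{1/[L:\bQ]}$. It is constant in unramified extensions, so the theorem of Golod and Shafarevich \cite{GS64} provides infinite families of number fields in which it is bounded. It is not known how small the bound can be. Under the generalized Riemann hypothesis it is at least $8 \pi e^\gamma \approx 44.7$ (see \cite{Odl90}). Martinet \cite{Mar78} found an infinite family of Galois number fields with root discriminant about $92.4$. Hajir and Maire \cite{HM02b}, and then Hajir, Maire and Ramakrishna \cite{HMR21}, brought the bound down to about $78.4$, using towers which are not required to be Galois over $\bQ$.

These constructions rely on genus theory, and therefore on having several ramified primes. The problem is harder if only one prime $p$ may ramify. For special values of $p$ there is a tamely ramified field with an infinite class field tower. The smallest example known to us is $\bQ(\mu_{877})$, of root discriminant about $870$, which is due to Schoof \cite{Sch86}. The first result valid for all $p$ was obtained by Hajir, Maire and Ramakrishna \cite{HMR20}, who constructed a solvable number field, unramified outside $p$, with an infinite $p$-class field tower. Their towers contain the first layer of the cyclotomic $\bZ_p$-extension, and so have root discriminant at least $p^{2 - 2/p}$. In the other direction, a field containing $\mu_p$ satisfies
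\begin{equation}\label{eqn_trivial_bound}
\rd(L) \geq \rd(\bQ(\mu_p)) = p^{1 - 1/(p-1)}.
\end{equation}
This leaves a gap between $p$ and $p^2$.

To close the gap one must allow wild ramification while keeping it very shallow. Extensions with wild ramification of bounded depth were studied by Hajir and Maire \cite{HM02a}. They showed that the root discriminant is bounded in such an extension, and drew attention to the difficulty of controlling the relations in its Galois group. The difficulty is a local one: one needs generators for a ramification subgroup of the Galois group of a local field. Abrashkin has given such generators modulo $p$-th commutators \cite{Abr95, Abr21}, but a description in bounded nilpotency class cannot show that a group is infinite.

\textbf{The results of this paper.} We show that (\ref{eqn_trivial_bound}) is asymptotically sharp, even for infinite families. The first part of the following statement is a special case of our main result, Theorem \ref{thm_main}.

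\begin{theorem}\label{intro_one_prime}
Let $p \geq 11$ be a prime.
\begin{enumerate}
\item There are infinitely many number fields $L$, Galois over $\bQ$, unramified outside $p$, and of $p$-power degree over $\bQ(\mu_p)$, such that
\[ \rd(L) < p^{1 + 11/(p-1)}. \]
If $p = 29$, then infinitely many of them satisfy $\rd(L) < 103$.
\item Suppose that $p$ is regular, and let $c < 5$. Then only finitely many Galois $p$-extensions $L / \bQ(\mu_p)$, unramified outside $p$, satisfy $\rd(L) \leq p^{1 + c/(p-1)}$.
\end{enumerate}
\end{theorem}

Thus the limit inferior of the root discriminants of the fields which contain $\mu_p$ and are unramified outside $p$ is $p + O(\log p)$. For $p$-extensions of $\bQ(\mu_p)$ with $p$ regular, the limit inferior exceeds $p$ by a quantity of exact order $\log p$. We do not determine the constant in this second term.

The main theorem applies over any base field unramified at $p$. Taking a field of degree 8 improves both Martinet's bound for Galois number fields and the bound of \cite{HMR21}.

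\begin{theorem}\label{intro_galois}
There is a number field $L$, Galois over $\bQ$ and unramified outside $\{3, 5, 7\}$, which has an infinite $5$-class field tower and satisfies
\[ \rd(L) < 3^{3/4} \, 5^{25/16} \, 7^{1/2} < 74.57. \]
\end{theorem}

Let $F$ be a number field unramified at $p$, and let $G$ be the Galois group of the maximal pro-$p$ extension of $F(\mu_p)$ unramified outside $p$. We do not try to present the quotient of $G$ by its deep ramification subgroups. Instead we construct a quotient of the algebra $\bF_p[[G]]$ in which these subgroups become trivial, and whose relations we can list. Two facts make the list short enough for the Golod--Shafarevich inequality to apply.
\begin{itemize}
\item In the range of depths that concerns us, a theorem of Deligne identifies the local Galois groups with those of fields of characteristic $p$. There a Galois representation is given by a Lang equation $\varphi(X) = MX$, and we bound its depth in terms of the divided derivatives of $M$, with no restriction on the nilpotency class.
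\item The group $\Gal(F(\mu_p)/F)$ grades all our algebras by $\bZ/(p-1)$. We give weight $j$ to a generator of depth $j$. The relations coming from the arithmetic of $F(\mu_p)$ are numerous, but they are spread among the degrees $1, \dots, p-1$, and a relation of degree $j$ has weight at least $j$. Most of them therefore cost very little.
\end{itemize}
The first point owes much to Abrashkin. The use of a connection to detect ramification is taken from \cite{Abr21}, and the auxiliary extension in the proof of Proposition \ref{prop_depth} is his device \cite{Abr95}. The second point extends the observation of Koch and Venkov \cite{KV75} that an involution can force relations to lie deep. It can also be seen as a version modulo $p$ of the weight filtration of \cite{HaM03}. The passage to finite inertia groups in Theorem \ref{intro_galois} uses the method of cutting from \cite{HMR21}.

\textbf{Organization of this paper.} In \S \ref{sec_recollections} we collect what we need about ramification groups and the Golod--Shafarevich inequality. In \S \ref{sec_lang} we bound the depth of the extension defined by a Lang equation. We use this in \S \ref{sec_local} to construct the local algebras. In \S \ref{sec_global} we amalgamate them, prove the main theorem, and deduce Theorems \ref{intro_one_prime} and \ref{intro_galois}.

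\textbf{Notation.} The letter $p$ denotes an odd prime. We put $e = p-1$ and $\Delta = \bF_p^\times$. We write $\omega$ for the mod $p$ cyclotomic character, and also for the tautological character of $\Delta$. The words ``unramified outside $p$'' place no condition on the infinite places.

The absolute Galois group of a field $E$ is denoted $G_E$. If $E$ is complete for a discrete valuation, with perfect residue field, then $G_E^u$ is the ramification subgroup in the upper numbering and $U_E^i$ is the $i$-th unit group. A Galois extension of $E$ has \emph{depth at most $r$} if $G_E^u$ acts trivially on it for all $u > r$. Its depth is the least such $r \geq 0$.

Algebras are associative and unital, but need not be commutative. Ideals in profinite algebras are two-sided and closed, and homomorphisms are continuous. We write $H^i(G)$ for $H^i(G, \bF_p)$.

\section{Recollections on ramification and the Golod--Shafarevich inequality}\label{sec_recollections}

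Let $E$ be complete for a discrete valuation $v_E$, with perfect residue field. We use the following facts from \cite[Ch. IV]{Ser79}. If $E'/E$ is a finite Galois extension with Herbrand function $\psi$, then $G_{E'}^{\psi(u)} = G_E^u \cap G_{E'}$. In particular, a tame base change of ramification index $m$ multiplies depths by $m$. If $L/E$ is a finite Galois extension with group $\Gamma$, then its different satisfies
\begin{equation}\label{eqn_different}
v_E(\mathfrak{D}_{L/E}) = \int_{-1}^\infty \left( 1 - |\Gamma^u|^{-1} \right) du.
\end{equation}

\begin{lemma}\label{lem_rd}
Let $F$ be a number field unramified at $p$. Let $L / F(\mu_p)$ be a finite Galois extension, unramified outside $p$ and of depth at most $r$ at each $p$-adic place. Then $\rd(L) < \rd(F) \, p^{1 + r/e}$.
\end{lemma}
\begin{proof}
The extension $F(\mu_p)/F$ is totally and tamely ramified of degree $e$ at each $p$-adic place. Normalize the valuation so that $v(p) = 1$. By (\ref{eqn_different}), the different of $L/F$ has valuation less than $(e-1)/e + (r+1)/e$.
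\end{proof}

The next result is the case of level 1 of Deligne's theorem on close local fields \cite[2.8, (3.5.1)]{Del84}.

\begin{theorem}\label{thm_deligne}
Let $F_v / \bQ_p$ be a finite unramified extension with residue field $k$, and let $E_0 = k((z))$. There is an isomorphism $G_{F_v} / G_{F_v}^1 \cong G_{E_0} / G_{E_0}^1$ which preserves the ramification filtrations in the upper numbering.
\end{theorem}

We use this isomorphism to regard $\omega$ as a character of $G_{E_0}$. It cuts out a totally ramified cyclic extension $E / E_0$ of degree $e$. We can therefore write $E = k((\pi))$, where $\pi^e$ is a uniformizer of $E_0$.

\begin{lemma}\label{lem_omega}
We have $\sigma(\pi) = \omega(\sigma) \pi$ for all $\sigma \in G_{E_0}$.
\end{lemma}
\begin{proof}
Let $K_v = F_v(\mu_p)$. Theorem \ref{thm_deligne} identifies $G_{K_v} / G_{K_v}^e$ with $G_E / G_E^e$, compatibly with the filtrations and with conjugation. Since $e \geq 2$, local class field theory gives an equivariant isomorphism $U_{K_v}^1 / U_{K_v}^2 \cong U_E^1 / U_E^2$. The action on the first group is by $\omega$, because $\zeta_p - 1$ is a uniformizer. The action on the second is by $\sigma \mapsto \sigma(\pi)/\pi$.
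\end{proof}

We now turn to algebras. Let $\cA = \bF_p \langle\langle \xi_1, \dots, \xi_d \rangle\rangle$ be an algebra of non-commutative power series, and give each $\xi_i$ a weight $w_i \in \bZ_{\geq 1}$. The weight of a monomial is the sum of the weights of its letters. We let $\Delta$ act on a monomial of weight $m$ by $\omega^m$. We say that an element of $\cA$ has \emph{type $m$} if every monomial occurring in it has weight at least $m$ and congruent to $m$ modulo $e$. The following observation is the reason for introducing the action of $\Delta$:
\begin{equation}\label{eqn_type}
\text{if $1 \leq j \leq e$, an $\omega^j$-eigenvector in the maximal ideal of $\cA$ has type $j$.}
\end{equation}

By a \emph{weighted algebra} we mean a quotient $\Lambda$ of such an algebra $\cA$ by the ideal generated by a countable family of relations $y_\nu$, each with a specified type $m_\nu \geq 1$. Its \emph{generator series} is $\sum_i t^{w_i}$ and its \emph{relation series} is $\sum_\nu t^{m_\nu}$. The group $\Delta$ acts on $\Lambda$. If $\fm$ is the maximal ideal of $\Lambda$, then $1 + \fm$ is a pro-$p$ group. We write $\Lambda_{>m}$ for the ideal generated by the monomials of weight greater than $m$.

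We use the Golod--Shafarevich inequality in the form due to Vinberg \cite{Vin65}, with weights (see \cite{Ers12}). The presentation need not be minimal.

\begin{lemma}\label{lem_GS}
Let $\Lambda$ be a weighted algebra. Suppose that, for some $t \in (0,1)$, the relation series converges and $P(t) = 1 - \sum_i t^{w_i} + \sum_\nu t^{m_\nu} < 0$. Then $\Lambda$ is infinite.
\end{lemma}
\begin{proof}
Write $y_\nu = \sum_i y_{\nu, i} \xi_i$. For each $m \geq 0$, right multiplication by the $y_{\nu,i}$ and by the $\xi_i$ gives an exact sequence
\[ \bigoplus_\nu \Lambda / \Lambda_{> m - m_\nu} \to \bigoplus_i \Lambda / \Lambda_{> m - w_i} \to \Lambda / \Lambda_{>m} \to \bF_p \to 0. \]
Let $a_m = \dim \Lambda / \Lambda_{>m}$, so that $a_m = 0$ if $m < 0$. We obtain $a_m - \sum_i a_{m - w_i} + \sum_\nu a_{m - m_\nu} \geq 1$. If $\Lambda$ were finite, the $a_m$ would be bounded, and we could sum these inequalities to get $P(t) \sum_m a_m t^m \geq (1-t)^{-1}$. This is a contradiction.
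\end{proof}

\section{The depth of a Lang torsor}\label{sec_lang}

Let $k$ be a perfect field of characteristic $p$, let $E = k((\pi))$, and put $T = \pi^{-1}$. Let $\overline{E}$ be an algebraic closure of $E$, and $E^s \subset \overline{E}$ the separable closure. Let $A$ be a finite local $\bF_p$-algebra with maximal ideal $\fm$ and residue field $\bF_p$. All tensor products are over $\bF_p$.

We write $\varphi$ for the endomorphism of $A \otimes \overline{E}$ which is the identity on $A$ and the $p$-th power map on $\overline{E}$. If $Y \in A \otimes \overline{E}$, we define $\deg Y$ to be the maximum of $-v_E(y)$ over the coordinates $y$ of $Y$ in a basis of $A$. Then
\[ \deg(Y + Y') \leq \max(\deg Y, \deg Y'), \quad \deg(YY') \leq \deg Y + \deg Y', \]
and $\deg \varphi(Y) = p \deg Y$.

Let $M = M(T) \in 1 + \fm \otimes k[T]$. By solving Artin--Schreier equations modulo successive powers of $\fm$, we can find $X \in 1 + \fm \otimes E^s$ such that
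\begin{equation}\label{eqn_lang}
\varphi(X) = M X.
\end{equation}
Any other invertible solution lies in $X A^\times$. The coordinates of $X$ therefore generate a finite Galois extension $E(X)/E$, which depends only on $M$. We define polynomials $B_l \in A \otimes k[T]$ by the identity
\begin{equation}\label{eqn_taylor}
M(T)^{-1} M(T(1 + \epsilon)) = 1 + \sum_{l \geq 1} B_l(T) \epsilon^l,
\end{equation}
in which the sum is finite.

\begin{proposition}\label{prop_depth}
Let $r > 0$, and suppose that $\deg(X^{-1} B_l X) \leq l r$ for every $l \geq 1$. Then $E(X)/E$ has depth at most $r$.
\end{proposition}
\begin{proof}
Neither the hypothesis nor the conclusion changes if we replace $k$ by its algebraic closure, so we do this. Suppose that the depth is $u > r$. Choose positive integers $b, m$, both prime to $p$, such that $r < b/m < u$. Then choose a power $q = p^N$ so large that
\begin{equation}\label{eqn_q_large}
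(q-1) b > q m r.
\end{equation}
Let $E_1 = k((\pi_1))$, where $\pi_1^m = \pi$. The extension $E_1(X)/E_1$ has depth $mu$. Let $E_2 = k((\pi_2))$, and embed $E_1$ in $E_2$ over $k$ by
\[ \pi_1^{-1} = \pi_2^{-q} \left( 1 - \pi_2^{(q-1)b} \right)^{1/b}. \]
Then $[E_2 : E_1] = q$, and $y = \pi_2^{-b}$ satisfies $y^q - y = \pi_1^{-b}$. Thus $E_2/E_1$ is Galois, its automorphisms being $\pi_2 \mapsto \pi_2 (1 + c \pi_2^b)^{-1/b}$ for $c \in \bF_q$, and it has a single ramification break at $b$. Since $mu > b$, the depth of $E_2(X)/E_2$ is
\begin{equation}\label{eqn_new_depth}
b + q(mu - b) > mu.
\end{equation}

We now solve (\ref{eqn_lang}) over $E_2$ in a second way. Let $\iota : E_1 \to E_2$ be the isomorphism which sends $\pi_1$ to $\pi_2$ and acts on $k$ by $c \mapsto c^{1/q}$, and extend it to algebraic closures. The extension $L = E_2(\iota X)$ of $E_2$ has depth $mu$. Let $\kappa = \varphi^N \circ \iota$. It is the identity on $k$, and it sends $T$ to $T_1 = \pi_2^{-mq}$. Hence $X_1 = \kappa(X) \in A \otimes L$ satisfies $\varphi(X_1) = M(T_1) X_1$.

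In $E_2$ we have $T = T_1 (1 + \epsilon)$, where $v_{E_2}(\epsilon) = (q-1)b$. Put
\[ H = X_1^{-1} M(T_1)^{-1} M(T) X_1 = 1 + \sum_{l \geq 1} \kappa(X^{-1} B_l X) \epsilon^l \in A \otimes L. \]
By hypothesis, the coordinates of the $l$-th term have $v_{E_2}$-valuation at least $l((q-1)b - qmr)$. This is positive by (\ref{eqn_q_large}). The product
\[ Y = H^{-1} \varphi(H^{-1}) \varphi^2(H^{-1}) \cdots \]
therefore converges to a unit of $A \otimes L$, and $\varphi(Y) = HY$. It follows that
\[ \varphi(X_1 Y) = M(T_1) X_1 H Y = M(T) X_1 Y. \]
So (\ref{eqn_lang}) has an invertible solution over $L$. Consequently $E_2(X) \subset L$, which contradicts (\ref{eqn_new_depth}).
\end{proof}

\section{Extensions of bounded depth -- local case}\label{sec_local}

Fix integers $a, s$ with $1 \leq a, s \leq p-2$, and put $r = a + s/e$. Note that $r < e$. We call a real number $t \in (0,1)$ \emph{admissible} if $t^s + t^e < 1$. For admissible $t$ we define
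\[ \beta(t) = t^{s+1} + \dots + t^{s+a} + \frac{t^p}{1 - t^p} \]
and
\begin{equation}\label{eqn_R}
R(t) = \frac{t^p}{1 - t^p} + \left( t^a + \frac{t^{pa}}{1 - t^a} \right) \frac{\beta(t)}{1 - t^s - t^e} + \frac{t^{pa+1}}{(1-t)(1-t^a)}.
\end{equation}

Let $F_v/\bQ_p$ be the unramified extension of degree $f$, with residue field $k$, and let $K_v = F_v(\mu_p)$. Let $D$ be the Galois group of the maximal pro-$p$ extension of $K_v$. By the Schur--Zassenhaus theorem, the Galois group of this extension over $F_v$ is a semidirect product $D \rtimes \Delta$, with projection $\omega$ to $\Delta$. We fix such a decomposition. This section is devoted to the following result.

\begin{theorem}\label{thm_local}
There is a weighted algebra $\Lambda$ and a $\Delta$-equivariant surjection $\bF_p[[D]] \to \Lambda$ with the following properties:
\begin{enumerate}
\item The subgroup $D^u$ maps to $1$ for every $u > r$.
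\item The generator series of $\Lambda$ is $f(t + \dots + t^a) + t^e$.
\item For admissible $t$, the relation series of $\Lambda$ is at most $f R(t)$.
\end{enumerate}
\end{theorem}

We first construct $\Lambda$. Let $\cA$ be the power series algebra on generators $\xi_{j,i}$ of weight $j$, for $1 \leq j \leq a$ and $1 \leq i \leq f$, and one generator $\xi_0$ of weight $e$. Choose an $\bF_p$-basis $b_1, \dots, b_f$ of $k$, and an element $b_0 \in k$ of non-zero trace. An element of $\cA \otimes k$ has type $m$ if its $f$ coordinates do. To impose it as a relation means to impose these $f$ coordinates. We put
\[ x_j = \sum_{i=1}^f \xi_{j,i} \otimes b_i, \qquad B = \sum_{j=1}^a x_j T^j, \qquad \partial = T \frac{d}{dT}. \]

We would like to solve the differential equation $\partial M = M B$. Set $M_0 = 1$ and $M_m = 0$ for $m < 0$. For $m \geq 1$, define recursively
\[ C_m = \sum_{j=1}^a M_{m-j} x_j, \qquad M_m = \begin{cases} m^{-1} C_m & \text{if } p \nmid m, \\ 0 & \text{if } p \mid m. \end{cases} \]
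We define
\[ M = (1 + \xi_0 \otimes b_0) \sum_{m \geq 0} M_m T^m \in (\cA \otimes k)[[T]]. \]
Then $\partial M = MB$ holds modulo the elements $C_m$ with $p \mid m$. We define $B_l = \sum_{m \geq 1} B_{l,m} T^m$ by (\ref{eqn_taylor}). For $y \in \cA \otimes k$, we define elements $\theta_i(y) \in \cA \otimes k$ by
\begin{equation}\label{eqn_theta}
M^{-1} \varphi(y) M = \sum_{i \geq 0} \theta_i(y) T^i.
\end{equation}
The coefficients of $T^m$ in $M$ and in $M^{-1}$ have type $m$. So $C_m$ and $B_{l,m}$ have type $m$, and if $y$ has type $m$ then $\theta_i(y)$ has type $m + i$.

Most of the relations are indexed by the nodes of a forest. Each node is labelled by a triple $(y, m, h)$, where $y \in \cA \otimes k$ has type $m$ and $h \geq 0$ is an integer. The roots are
\[ (x_j, j, a - j) \quad (1 \leq j \leq a), \qquad (B_{l,m}, m, la - m) \quad (l \geq p, \ 1 \leq m \leq la). \]
The children of a node $(y, m, h)$ are
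\[ (\theta_i(y), \, m + i, \, ph + s - i) \quad (0 \leq i \leq ph + s). \]
We define $\Lambda$ to be the quotient of $\cA$ by the following relations:
\begin{itemize}
\item[(R1)] $C_m$, for each $m \geq 1$ divisible by $p$.
\item[(R2)] $B_{l,m}$, for each $l \geq p$ and $m > la$.
\item[(R3)] $\theta_i(y)$, for each node $(y, m, h)$ and each $i > ph + s$ such that either $i \leq ph + s + a$ or $p \mid i$.
\end{itemize}
Their specified types are $m$, $m$ and $m+i$ respectively.

\begin{lemma}\label{lem_count}
If $t$ is admissible, then the relation series of $\Lambda$ is at most $f R(t)$.
\end{lemma}
\begin{proof}
We omit the common factor $f$. The relations (R1) and (R2) contribute the first and last terms of (\ref{eqn_R}). The relations (R3) attached to a single node $(y,m,h)$ contribute at most $t^{m + ph} \beta(t)$.

Call $t^{m+ph}$ the mass of the node $(y,m,h)$. The total mass of its children is
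\[ \sum_{h' = 0}^{ph + s} t^{m + ph + s - h' + p h'} \leq t^{m + ph} \frac{t^s}{1 - t^e}. \]
The roots $(x_j, j, a-j)$ have total mass at most $t^a/(1 - t^e)$. For a given $l \geq p$, the roots $(B_{l,m}, m, la - m)$ have total mass at most $t^{la}/(1 - t^e)$. The mass of the whole forest is therefore at most
\[ \left( t^a + \frac{t^{pa}}{1 - t^a} \right) \frac{1}{1 - t^e} \left( 1 - \frac{t^s}{1 - t^e} \right)^{-1}. \]
Multiplying by $\beta(t)$ gives the middle term of (\ref{eqn_R}).
\end{proof}

Let $E = k((\pi))$ be the field of Lemma \ref{lem_omega}, and identify $T$ with $\pi^{-1}$. Let $A = \Lambda / \Lambda_{>N}$ for some $N \geq 1$. The image of $M$ is then a polynomial in $T$, and we are in the situation of \S \ref{sec_lang}.

\begin{lemma}\label{lem_depth}
Let $X \in A \otimes E^s$ be an invertible solution of $\varphi(X) = MX$. Then $E(X)/E$ has depth at most $r$.
\end{lemma}
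\begin{proof}
We work with images in $A \otimes \overline{E}$. By (R1) we have $\partial M = MB$. The left-hand side $Y$ of (\ref{eqn_theta}) therefore satisfies $\partial Y = YB - BY$, that is,
\[ i \, \theta_i(y) = \sum_{j=1}^a \left( \theta_{i-j}(y) x_j - x_j \theta_{i-j}(y) \right). \]
Using (R3) and induction on $i$, we find that if $(y, m, h)$ is a node, then $\theta_i(y) = 0$ for all $i > ph + s$.

For $y \in A \otimes k$, put $\delta(y) = \deg(X^{-1} y X)$. We claim that
\begin{equation}\label{eqn_claim}
\delta(y) \leq h + s/e \quad \text{for every node } (y, m, h).
\end{equation}
Let $\eta$ be the supremum of $\delta(y) - h - s/e$ over all nodes. We have $\eta < \infty$, since $\delta(y) \leq \deg X + \deg X^{-1}$. For any node $(y,m,h)$,
\[ \varphi(X^{-1} y X) = X^{-1} M^{-1} \varphi(y) M X = \sum_{i = 0}^{ph+s} X^{-1} \theta_i(y) X \, T^i. \]
Applying the definition of $\eta$ to the children of this node gives
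\[ p \, \delta(y) \leq \max_i \left( i + (ph + s - i) + s/e + \eta \right) = p(h + s/e) + \eta. \]
Thus $p \eta \leq \eta$, and so $\eta \leq 0$. This proves (\ref{eqn_claim}).

We can now check the hypothesis of Proposition \ref{prop_depth}. If $l \geq p$, then (R2) and (\ref{eqn_claim}) give $\deg(X^{-1} B_l X) \leq la + s/e \leq lr$. If $l < p$, then
\[ B_l = \frac{1}{l!} M^{-1} \partial (\partial - 1) \cdots (\partial - l + 1) M. \]
Since $\partial M = MB$, this is an $\bF_p$-linear combination of products of at most $l$ factors of the form $x_j T^j$. By (\ref{eqn_claim}) we have $\deg(X^{-1} x_j T^j X) \leq r$. So $\deg(X^{-1} B_l X) \leq lr$ in this case too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_local}]
Property (2) holds by construction, and property (3) is Lemma \ref{lem_count}. It remains to construct the homomorphism.

Let $\fm$ be the maximal ideal of $\Lambda$. For each $N$, the solutions of $\varphi(X) = MX$ over $\Lambda/\Lambda_{>N}$ which are congruent to $1$ modulo $\fm$ form a finite non-empty set. We can therefore choose a compatible system of solutions, which we denote $X$.

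Let $G_{E_0}$ act on $(\Lambda/\Lambda_{>N}) \otimes E^s$ diagonally, the action on the first factor being through $\omega : G_{E_0} \to \Delta$. This action commutes with $\varphi$. It also fixes $M$, by Lemma \ref{lem_omega} and because the coefficient of $T^m$ has type $m$. Hence $\sigma(X) = X \rho(\sigma)$ for some $\rho(\sigma) \in 1 + \fm$, and
\[ G_{E_0} \to (1 + \fm) \rtimes \Delta, \qquad \sigma \mapsto (\rho(\sigma), \omega(\sigma)) \]
is a homomorphism. By Lemma \ref{lem_depth}, it is trivial on $G_E^u = G_{E_0}^{u/e}$ for $u > r$.

Since $r < e$, Theorem \ref{thm_deligne} turns this into a homomorphism of $G_{F_v}$, trivial on $G_{K_v}^u$ for $u > r$. It factors through $D \rtimes \Delta$, because $1 + \fm$ is pro-$p$. After conjugating by an element of $1 + \fm$, we can assume that it is the identity on $\Delta$. We obtain a $\Delta$-equivariant homomorphism $\bF_p[[D]] \to \Lambda$ satisfying (1).

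To prove that it is surjective, it suffices to show that the elements $\rho(\sigma) - 1$, for $\sigma \in G_E$, span $\fm/\fm^2$. Modulo $\fm^2$ we have
\[ M \equiv 1 + \xi_0 \otimes b_0 + \sum_{j,i} \xi_{j,i} \otimes j^{-1} b_i T^j. \]
Hence $\rho(\sigma) \equiv 1 + \chi_0(\sigma) \xi_0 + \sum_{j,i} \chi_{j,i}(\sigma) \xi_{j,i}$, where $\chi_0$ and $\chi_{j,i}$ are the Artin--Schreier characters of $b_0$ and $j^{-1} b_i T^j$. These characters are linearly independent, since $1 \leq j < p$ and $b_0$ has non-zero trace. The theorem follows.
\end{proof}

\section{Extensions of bounded depth -- global case}\label{sec_global}

We keep the notation $a$, $s$, $r$ and $R(t)$ of \S \ref{sec_local}. Let $F$ be a number field of degree $n$ and signature $(r_1, r_2)$, unramified at $p$, and let $K = F(\mu_p)$. For $1 \leq j \leq e$, we put $c_j = r_2$ if $j$ is odd and $c_j = r_1 + r_2$ if $j$ is even. Here is our main result.

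\begin{theorem}\label{thm_main}
Let $\Omega$ be the maximal pro-$p$ extension of $K$ which is unramified outside $p$ and has depth at most $r$ at each $p$-adic place. Suppose that there is an admissible $t$ such that
\begin{equation}\label{eqn_main}
1 + t - t^e + \sum_{j=1}^e c_j t^j - n \sum_{j=1}^a t^j + n R(t) < 0.
\end{equation}
Then:
\begin{enumerate}
\item The extension $\Omega/K$ is infinite. Every number field $L \subset \Omega$ satisfies $\rd(L) < \rd(F) \, p^{1 + r/e}$.
\item Suppose further that $[F_v : \bQ_p](t + \dots + t^a) + t^e < 1$ for each place $v \mid p$ of $F$. Then $\Omega/K$ has an infinite subextension, Galois over $F$, with finite inertia groups.
\end{enumerate}
\end{theorem}

We begin by describing the global Galois group in terms of the local ones. Let $S$ be the set of $p$-adic places of $F$. Each of them is totally ramified in $K$. Let $G$ be the Galois group of the maximal pro-$p$ extension of $K$ unramified outside $p$. It is finitely generated. We write the Galois group of this extension over $F$ as $G \rtimes \Delta$.

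For $v \in S$, let $D_v \rtimes \Delta$ be the local group of \S \ref{sec_local}. All complements to $G$ are conjugate, so we can choose the homomorphism $D_v \rtimes \Delta \to G \rtimes \Delta$ to be the identity on $\Delta$. Let $g_1, \dots, g_d$ generate $G$, and let $\Phi_0$ be the free pro-$p$ group on the $\Delta$-set $\Delta \times \{ 1, \dots, d \}$. We map it to $G$ by $(\tau, i) \mapsto \tau g_i \tau^{-1}$. Let $\Phi$ be the free pro-$p$ product of $\Phi_0$ and the groups $D_v$. We have a $\Delta$-equivariant surjection $\Phi \to G$. Let $N$ be its kernel, and let $J$ be the kernel of $\bF_p[[\Phi]] \to \bF_p[[G]]$.

\begin{lemma}\label{lem_global_relations}
The ideal $J$ is generated by finitely many eigenvectors for $\Delta$. They can be chosen so that, for each $1 \leq j \leq e$, the number with eigencharacter $\omega^j$ is at most
\begin{equation}\label{eqn_multiplicity}
d + c_j + \delta_{j,1} + (|S| - 1) \delta_{j,e}.
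\end{equation}
\end{lemma}
\begin{proof}
Let $I$ be the augmentation ideal of $\bF_p[[\Phi]]$. The map $z \mapsto z - 1$ induces an equivariant surjection $N / N^p [N, \Phi] \to J / (IJ + JI)$. The order of $\Delta$ is prime to $p$, so eigenvectors in $J/(IJ + JI)$ lift to eigenvectors in $J$. By Nakayama's lemma, it is enough to show that (\ref{eqn_multiplicity}) is the multiplicity of $\omega^{-j}$ in the dual space $H^1(N)^\Phi$.

Consider the exact sequence
\[ 0 \to H^1(G) \to H^1(\Phi) \to H^1(N)^\Phi \to H^2(G) \to H^2(\Phi). \]
We have $H^1(\Phi) = H^1(\Phi_0) \oplus \bigoplus_v H^1(D_v)$ and $H^2(\Phi) = \bigoplus_v H^2(D_v)$ \cite[\S 4.1]{NSW08}. The cohomology groups of $D_v$ agree with those of $G_{K_v}$. Those of $G$ agree with those of the Galois group of the maximal extension of $K$ unramified outside $p$ \cite[(7.5.8), (10.4.8)]{NSW08}. Their $\omega^{-j}$-eigenspaces are the corresponding cohomology groups over $F_v$ and over $F$, with coefficients in $\bF_p(j)$.

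Write $h^i_j$ for the dimension of the $\omega^{-j}$-eigenspace of $H^i$. Tate's local and global Euler characteristic formulae \cite[(7.3.1), (8.7.4)]{NSW08} give
\begin{equation}\label{eqn_euler}
h^1_j(D_v) - h^2_j(D_v) = [F_v : \bQ_p] + \delta_{j,e}, \qquad h^1_j(G) - h^2_j(G) = n - c_j + \delta_{j,e}.
\end{equation}
We also have $h^1_j(\Phi_0) = d$. By the Poitou--Tate sequence \cite[(8.6.10)]{NSW08}, the cokernel of $H^2(G) \to \bigoplus_v H^2(D_v)$ is dual to $\mu_p$, and so is one-dimensional with character $\omega^{-1}$. The required multiplicity is therefore
\[ d + (n + |S| \delta_{j,e}) - (n - c_j + \delta_{j,e}) + \delta_{j,1}, \]
which equals (\ref{eqn_multiplicity}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
For $v \in S$, let $\bF_p[[D_v]] \to \Lambda_v$ be the surjection given by Theorem \ref{thm_local}. The algebra $\Lambda_0 = \bF_p[[\Phi_0]]$ is a power series algebra with cotangent space $\bF_p[\Delta]^d$. It therefore has a system of free generators consisting of $d$ eigenvectors of character $\omega^j$ for each $1 \leq j \leq e$. We give these weight $j$.

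Let $\Lambda'$ be the weighted algebra whose generators and relations are those of $\Lambda_0$ and of all the $\Lambda_v$. The universal property of the free product gives a $\Delta$-equivariant homomorphism $\bF_p[[\Phi]] \to \Lambda'$. It is surjective, as its image contains all the generators. Let $\Lambda$ be the quotient of $\Lambda'$ by the image of $J$. We obtain a $\Delta$-equivariant surjection
\[ \bF_p[[G]] \to \Lambda. \]

By Lemma \ref{lem_global_relations} and (\ref{eqn_type}), $\Lambda$ is a weighted algebra. Its generator series is
\[ d \sum_{j=1}^e t^j + n \sum_{j=1}^a t^j + |S| t^e, \]
and its relation series is at most
\[ n R(t) + \sum_{j=1}^e (d + c_j) t^j + t + (|S| - 1) t^e. \]
By (\ref{eqn_main}) and Lemma \ref{lem_GS}, the algebra $\Lambda$ is infinite. The image of $G$ in $\Lambda^\times$ spans a dense subspace of $\Lambda$, so it is infinite too. The corresponding extension $\Omega'/K$ is Galois over $F$. It is contained in $\Omega$, because $D_v^u$ maps to $1$ for all $v \in S$ and $u > r$. The bound on root discriminants follows from Lemma \ref{lem_rd}, since the root discriminant does not increase on passing to a subfield. This proves (1).

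Under the hypothesis of (2), the generator series of $\Lambda_v$ is less than $1$ at $t$. The sum of $t^{\text{weight}}$ over all monomials in the generators of $\Lambda_v$ then converges. We can therefore add all such monomials of sufficiently large weight to the relations of $\Lambda_v$ while preserving the strict inequality needed for Lemma \ref{lem_GS}. The algebras $\Lambda_v$ are now finite. The same argument produces an infinite extension $\Omega'$ in which the decomposition groups at the $p$-adic places are finite.
\end{proof}

If $F$ is Galois over $\bQ$, then so is $\Omega$, by its maximality. In this case $\Omega$ is a union of Galois number fields. We finish by proving the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{intro_one_prime}]
For the first part, we apply Theorem \ref{thm_main} with $F = \bQ$ and $t = 5/6$, taking $a$ and $s$ from the table below. In each case $t$ is admissible. The left-hand side of (\ref{eqn_main}) is
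\[ 1 - (t^3 + t^5 + t^7 + t^9) + Q(t) + R(t), \qquad \text{where } Q(t) = \sum_{\substack{a < j < e \\ j \text{ even}}} t^j. \]
We have $t^3 + t^5 + t^7 + t^9 > 1.453$, and the following upper bounds hold.
\[
\begin{array}{c|cccccc}
p & 11 & 13 & 17 & 19 & 23 & \geq 29 \\ \hline
a & 9 & 10 & 10 & 10 & 10 & 10 \\
s & 9 & 11 & 13 & 13 & 13 & 13 \\
Q(t) \leq & 0 & 0 & 0.191 & 0.245 & 0.308 & 0.368 \\
R(t) \leq & 0.438 & 0.247 & 0.131 & 0.112 & 0.090 & 0.077
\end{array}
\]
In the last column we have used the bound $Q(t) \leq t^{12}/(1 - t^2)$, and the fact that (\ref{eqn_R}) decreases with $p$ when $a$, $s$ and $t$ are fixed. In every column $Q(t) + R(t) < 0.453$, so (\ref{eqn_main}) holds. Since $r < 11$, the first assertion follows. When $p = 29$ we have $r = 10 + 13/28$, and $29^{1 + r/28} < 103$.

For the second part, let $p$ be regular and let $G$ be as above, with $F = \bQ$. The field $K$ has no unramified $p$-extension, so the inertia group at the unique $p$-adic place is all of $G$. Thus $G$ has a ramification filtration by normal subgroups $G^u$. We claim that $G/G^5$ is finite.

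Regularity and Kummer theory give $H^2(G) = 0$. By (\ref{eqn_euler}), we have $h^1_j(G) = 1$ for $j = 1, 3$ and $h^1_j(G) = 0$ for $j = 2, 4$. The $\Delta$-stable subspace $H^1(G/G^5) \subset H^1(G)$ consists of the characters of depth at most $4$. A character of depth $b$ is non-trivial on $U_{K_v}^b/U_{K_v}^{b+1}$, on which $\Delta$ acts by $\omega^b$. If it is an eigenvector, its eigencharacter must therefore be $\omega^{-b}$. The $\omega^{-1}$-eigenspace of $H^1(G)$ cuts out $K(p^{1/p})$, which has depth $p$. Only the $\omega^{-3}$-eigenspace remains, and so $G/G^5$ is procyclic. It is then the Galois group of an abelian extension of $K$ of bounded conductor, and is finite as claimed.

Now let $L/K$ run through infinitely many finite Galois $p$-extensions unramified outside $p$, with groups $\Gamma$. Since $G$ is finitely generated, $|\Gamma| \to \infty$. By the claim, $|\Gamma^5| \to \infty$. Formula (\ref{eqn_different}) shows that the valuation of the different of $L/K$ has limit inferior at least $6$. Hence
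\[ \liminf \rd(L) \geq p^{(e-1)/e + 6/e} = p^{1 + 5/e}. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_galois}]
Let $F$ be the ray class field of conductor $3$ of $\bQ(\sqrt{-7})$. The field $\bQ(\sqrt{-7})$ has class number one and $3$ is inert in it, so the ray class group is $\bF_9^\times / \{ \pm 1 \}$, cyclic of order $4$. Thus $F$ is totally complex of degree $8$ and Galois over $\bQ$. The conductor-discriminant formula gives $|d_F| = 7^4 \cdot 9^3$, so $\rd(F) = 3^{3/4} \, 7^{1/2}$. The prime $5$ is inert in $\bQ(\sqrt{-7})$ and congruent to $-1$ modulo $3$. Therefore $[F_v : \bQ_5] = 2$ for each $v \mid 5$.

We apply Theorem \ref{thm_main} with $p = 5$, $a = 2$, $s = 1$ and $t = 1/3$. Then $r = 9/4$ and $1 - t^s - t^e = 53/81$. We have
\[ R(t) = \frac{1}{242} + \left( \frac{1}{9} + \frac{1}{52488} \right) \frac{81}{53} \left( \frac{4}{27} + \frac{1}{242} \right) + \frac{1}{104976} < 0.031. \]
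The left-hand side of (\ref{eqn_main}) is
\[ 1 - 3t - 4t^2 + 4t^3 + 3t^4 + 8 R(t) < -\frac{7}{27} + 0.248 < 0. \]
Moreover $2(t + t^2) + t^4 = 73/81 < 1$. So there is an infinite subextension $\Omega'$ of $\Omega/K$, Galois over $F$, with finite inertia groups.

The Galois closure $\Omega''$ of $\Omega'$ over $\bQ$ is a compositum of finitely many conjugates of $\Omega'$. It is contained in $\Omega$, and its inertia groups are again finite. Choose an open normal subgroup of $\Gal(\Omega''/\bQ)$ which is contained in $\Gal(\Omega''/K)$ and meets the inertia groups at $3$, $5$ and $7$ trivially, and let $L$ be its fixed field. Then $L/\bQ$ is Galois, $\Omega''/L$ is an infinite unramified pro-$5$ extension, and $\rd(L) < \rd(F) \, 5^{25/16}$.
\end{proof}

\end{document}
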